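\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tod}{\stackrel{d}{\longrightarrow}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title{Normal approximation and phase transition for the two-dimensional stochastic heat equation with L\'evy noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the plane, the stochastic heat equation with multiplicative Gaussian white noise has no random field solution. With pure-jump L\'evy white noise it has one, of infinite variance. We determine the limit of this solution, without any mollification, when the jumps are powers of a small parameter $\eps$ and the noise has variance $4\pi b/\log(1/\eps)$. Below a critical value of $b$, the solution is asymptotically log-normal and its spatial averages have Edwards--Wilkinson fluctuations. For positive jumps, its logarithm has the same fluctuations, and above the critical value the solution dies out. The constants differ from those known for mollified Gaussian noise and are governed by a Derrida--Retaux equation. For jumps of order $\eps$ we solve this equation. The critical value is then the Euler--Gompertz constant $\int_0^\infty e^{-w}(1+w)^{-1}\,\dd w=0.5963\ldots$
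\end{abstract}

\section{Introduction}

Gaussian white noise usually enters a stochastic PDE as an idealization of many small independent shocks. One can test this idealization by driving the equation with the shocks themselves and letting their size tend to zero. For the heat equation on an interval, Chong and Delerue \cite{CD} gave a complete answer. If $\dot L^\eps$ is a L\'evy white noise with L\'evy measure $Q^\eps$ and variance $\sigma^2(\eps)$, then the solution driven by $\dot L^\eps/\sigma(\eps)$ converges in law to the solution driven by Gaussian noise exactly when
\begin{equation}\label{AR}
\sigma^{-2}(\eps)\int_{|z|>\kappa\sigma(\eps)}z^2\,Q^\eps(\dd z)\longrightarrow0\quad\text{for all }\kappa>0 .
\end{equation}
The same condition governs L\'evy processes \cite{AR,CR} and the one-dimensional wave equation \cite{De}. In all these cases, the limit retains no information about the jumps.

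The situation changes in the critical dimension two. The equation
\begin{equation}\label{SHE}
\partial_tu^\eps(t,x)=\tfrac12\Delta u^\eps(t,x)+u^\eps(t,x)\dot L^\eps(t,x),\qquad (t,x)\in(0,\infty)\times\R^2,
\end{equation}
is still well posed \cite{SLB,BL22,BCL}, but its Gaussian counterpart is not. What, then, does the normal approximation converge to?

For Gaussian noise that is \emph{mollified} in space, and for lattice polymers, there is a detailed theory. Caravenna, Sun and Zygouras \cite{CSZ17} found a phase transition when the variance of the noise decays logarithmically in the cutoff. Below the critical point, the solution is log-normal and has Edwards--Wilkinson fluctuations. Its logarithm, which solves the KPZ equation, has the same fluctuations \cite{CSZ20,Gu}. Above the critical point, polymer partition functions die out \cite{BL17,BCT}, and at the critical point one obtains the stochastic heat flow \cite{CSZ23,Ts,DHP}. Throughout this theory, the critical point and the limiting variances are read off from second moments. For \eqref{SHE} this is impossible, since the second moment is infinite for every $\eps$, however weak the noise \cite{CK}. To our knowledge, no limit theorem of this kind was known for \eqref{SHE}.

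Our first contribution is to establish the phase transition for \eqref{SHE}, together with the log-normal, Edwards--Wilkinson and KPZ limit theorems in the whole subcritical phase. Our second contribution is to compute the constants, which are not the Gaussian ones. Suppose that $u^\eps(0,\cdot)=1$, that the jumps are positive and of order $\eps$, and that $\sigma^2(\eps)\sim4\pi b/\log(1/\eps)$. Then $u^\eps(t,x)$ has a nonzero limit in law if and only if
\begin{equation}\label{gomp}
b<\int_0^\infty\frac{e^{-w}}{1+w}\,\dd w=0.596347\ldots
\end{equation}
In this case the limit is log-normal. The variance $V$ of its logarithm, and the factor $D$ by which the equation amplifies the variance of the noise at large scales, are given by
\begin{equation}\label{VD}
\int_0^V\frac{e^{-w}}{1+w}\,\dd w=b,\qquad D=(1+V)e^V .
\end{equation}
For mollified Gaussian noise, $D=e^V$ whatever the mollification scale. So although \eqref{AR} holds, $\dot L^\eps$ cannot be replaced by a mollified Gaussian white noise of the same variance.

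The reason is that atoms of the noise that lie close together act as one larger atom. A given type of cluster is rare in a small box, where it contributes to the second moment but not to the law. In a large box it is abundant and acts as additional Gaussian noise. Clusters also merge into new clusters as the scale grows. On a logarithmic scale, these effects combine into the recursion $y=(y'+y''-h)^+$, which Derrida and Retaux \cite{DR} introduced as a toy model for depinning.

The main difficulty is to discard the rare clusters from all orders of the chaos expansion at once. Moment inequalities that lose a constant factor at each order, such as the decoupling inequalities used in \cite{BCL}, cannot reach the critical point. We work in $L^p$ with $2-p$ of order $1/\log(1/\eps)$, and interpolate between a crude $L^1$-bound and the exact $L^2$-isometry. The loss per order then tends to one, while rare clusters are still suppressed.

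Section~\ref{sec:res} states the results and outlines the proof. Section~\ref{sec:proof} contains the details.

\section{Results}\label{sec:res}

\subsection{Preliminaries}

For $\eps\in(0,1)$, let $\mu^\eps$ be a Poisson random measure on $E=\R\times\R^2\times\R$ with intensity $\nu^\eps=\dd t\,\dd x\,Q^\eps(\dd z)$, where $Q^\eps$ is a L\'evy measure with $0<\sigma^2(\eps)=\int z^2\,Q^\eps(\dd z)<\infty$. The noise is $L^\eps(\dd t,\dd x)=\int z\,(\mu^\eps-\nu^\eps)(\dd t,\dd x,\dd z)$. We say that the jumps are \emph{positive} if every $Q^\eps$ is carried by $(0,\infty)$.

Put $\ell=\log(1/\eps)$ and write jump sizes as $|z|=\eps^r$. The measure
\[
\rho_\eps(B)=\frac{\ell}{4\pi}\int z^2\,\one_B\Big(\frac{\log|z|}{\log\eps}\Big)\,Q^\eps(\dd z),\qquad B\in\mathcal B(\R),
\]
records how the variance is distributed over the exponents $r$. We assume throughout that, as $\eps\to0$,
\begin{equation}\label{A}
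\rho_\eps\longrightarrow b\rho\ \text{ weakly},\qquad \limsup_{\eps\to0}\int e^{\theta r}\,\rho_\eps(\dd r)<\infty\quad\text{for all }\theta>0,
\end{equation}
where $b>0$ and $\rho$ is a probability measure on an interval $[r_-,r_+]\subset(0,\infty)$. This implies \eqref{AR}, as well as
\begin{equation}\label{pmom}
\sigma^2(\eps)\sim\frac{4\pi b}{\ell},\qquad \int|z|^{2-\theta/\ell}\,Q^\eps(\dd z)=O(1/\ell)\quad\text{for all }\theta>0 .
\end{equation}

Let $g_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$ and $P_t\phi=g_t*\phi$, and fix a bounded measurable initial condition $u_0$. If $\int|z|^p\,Q^\eps(\dd z)<\infty$ for some $p\in(1,2)$, which is the case for small $\eps$, then by \cite{SLB} the equation
\begin{equation}\label{mild}
u^\eps(t,x)=P_tu_0(x)+\int_0^t\int_{\R^2}g_{t-t'}(x-y)u^\eps(t',y)\,L^\eps(\dd t',\dd y)
\end{equation}
has a unique predictable solution whose $p$th moments are bounded on each $[0,T]\times\R^2$. This \emph{mild solution} to \eqref{SHE} is the $L^p$-limit of the Picard iterates.

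The constants in our theorem come from the following function. For $\mathbf s\in[0,\infty)^n$, $\mathbf r\in\R^n$ and $A=\{i_1<\dots<i_m\}\subseteq\{1,\dots,n\}$, let $i_0=0$ and
\begin{equation}\label{Y}
Y_A(\mathbf s,\mathbf r)=\sum_{j=1}^m\Big(\min_{i_{j-1}<i\le i_j}s_i-r_{i_j}\Big),\qquad Y=\max_AY_A\ \ge\ Y_\emptyset=0 .
\end{equation}
To interpret this, think of a starting point followed by $n$ atoms of sizes $\eps^{r_i}$, separated by time gaps $\eps^{s_i}$ and diffusive distances. The expected number of copies of the subconfiguration $A$ in the noise is roughly $\eps^{2Y_A}$. Thus $Y=0$ means that no subconfiguration is rare.

We call $(\mathbf s,\mathbf r)$ a \emph{cluster} if $s_i>s_1$ for all $i\ge2$. For $s\ge0$ define
\begin{equation}\label{cn}
c_n(s)=\int_{(s,\infty)^{n-1}\times\R^n}\one_{\{Y((s,s_2,\dots,s_n),\mathbf r)=0\}}\,\dd s_2\cdots\dd s_n\,\rho^{\otimes n}(\dd\mathbf r),\qquad G(s)=\sum_{n\ge1}c_n(s)b^n .
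\end{equation}
Let $b_c=b_c(\rho)$ be the radius of convergence of $\sum_nc_n(0)b^n$, and set
\[
V=\int_0^\infty G(s)\,\dd s,\qquad D=G(0)/b .
\]
Lemma~\ref{lem:c} shows that $0<b_c<\infty$ and that $V$ and $D$ are finite for $b<b_c$.

\subsection{Main result}

\begin{Theorem}\label{main}
Assume \eqref{A} and let $\eps\to0$.
\begin{enumerate}
\item[(i)] Let $b<b_c$ and $t>0$. For $i,j\le k$, let $y_i^\eps\to y_i$ in $\R^2$ and $\log(|y^\eps_i-y^\eps_j|^2)/\log\eps\to s_{ij}\in[0,\infty]$, where $s_{ii}=\infty$. Then
\[
\big(u^\eps(t,y_i^\eps)\big)_{i\le k}\tod\big(P_tu_0(y_i)\,e^{N_i-V/2}\big)_{i\le k},
\]
where $(N_i)$ is a centered Gaussian vector with $\E[N_iN_j]=\int_0^{s_{ij}}G(s)\,\dd s$.
\item[(ii)] Let $b<b_c$. Jointly for finitely many $t>0$ and $\phi\in C_c^\infty(\R^2)$,
\[
\sigma(\eps)^{-1}\langle u^\eps(t,\cdot)-P_tu_0,\phi\rangle\tod\langle U(t),\phi\rangle ,
\]
where $\partial_tU=\frac12\Delta U+\sqrt D\,(P_tu_0)\,\dot W$, $U(0)=0$, and $\dot W$ is a Gaussian space--time white noise.
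\item[(iii)] Let $b<b_c$ and $u_0=1$, and let the jumps be positive. For $t>0$ and $\phi\in C_c^\infty(\R^2)$,
\[
\sigma(\eps)^{-1}\big\langle\log u^\eps(t,\cdot)-\E[\log u^\eps(t,\cdot)]-(u^\eps(t,\cdot)-1),\phi\big\rangle\longrightarrow0\quad\text{in }L^1 .
\]
In particular, $\sigma(\eps)^{-1}(\log u^\eps-\E[\log u^\eps])$ converges to $U$ in the sense of (ii).
\item[(iv)] Let the jumps be positive and $t>0$. If $b\ge b_c$, then $u^\eps(t,x)\to0$ in probability for every $x$. If $b>b_c$, then also $\int_B|u^\eps(t,x)|\,\dd x\to0$ in probability for every ball $B$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{explicit}
Let $\rho=\delta_1$ and $\Psi(v)=\int_0^ve^{-w}(1+w)^{-1}\,\dd w$. Then $b_c=\Psi(\infty)$ is the Euler--Gompertz constant in \eqref{gomp}. For $b<b_c$ we have $G(s)=b\,(\Psi^{-1})'(b(1-s))$ on $[0,1]$ and $G=0$ on $(1,\infty)$. In particular, \eqref{VD} holds.
\end{Theorem}

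\begin{Remark}
Let $Q\ne0$ satisfy $\int(|z|^{p_0}+z^2)\,Q(\dd z)<\infty$ for some $p_0<2$. Let $Q^\eps$ be the image of $Q$ under $z\mapsto\eps^{1+o(1)}z$, multiplied by the constant that makes $\sigma^2(\eps)=4\pi b/\ell$. Then \eqref{A} holds with $\rho=\delta_1$. This covers Poisson noise with one jump size and the normalized small jumps of a stable noise.

By diffusive scaling, it also covers a \emph{fixed} noise with L\'evy measure $Q$ and a small coupling constant $\beta$. If that noise has variance one and positive jumps, the flat solution therefore passes from log-normal behavior to extinction at time $\exp((4\pi\Psi(\infty)+o(1))/\beta^2)$.
\end{Remark}

\begin{Remark}
For Gaussian white noise of variance $4\pi b/\ell$, mollified at distance $\eps^{a/2}$ with $ab<1$, the results of \cite{CSZ17} give $V=-\log(1-ab)$ and $D=(1-ab)^{-1}=e^V$. No choice of $a$ reproduces both constants in \eqref{VD}.
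\end{Remark}

\begin{Remark}
Theorem~\ref{main} does not describe spatial averages at $b=b_c$. We expect that a finer tuning of $Q^\eps$ leads to the stochastic heat flow of \cite{CSZ23}, but we do not prove this. Unlike \cite{CD}, we only treat a linear noise coefficient.
\end{Remark}

\begin{proof}[Proof of Theorem~\ref{main}]
The field $u^\eps(Tt,\sqrt Tx)$ solves \eqref{SHE} with the jumps divided by $T$ and their intensity multiplied by $T^2$. This preserves $\sigma(\eps)$ and \eqref{A}. So we may assume $t=1$ in (i), (iii) and (iv), and that all times are at most $\frac12$ in (ii). From now on we write $\mu$, $\nu$, $\sigma$ for $\mu^\eps$, $\nu^\eps$, $\sigma(\eps)$.

A \emph{chain} is a tuple of points $\zeta_i=(t_i,x_i,z_i)\in E$ with $0<t_1<\dots<t_n\le1$. All kernels $h$ on $E^n$ vanish off the set of chains, and $I_n(h)$ is the iterated integral of $h$ with respect to $\mu-\nu$. Call $h$ \emph{elementary} if it is bounded and vanishes outside $B^n$ for some $B$ with $\nu(B)<\infty$. Then $I_n(h)=\int h\,\dd(\mu-\nu)^{\otimes n}$ pathwise. For $1\le p\le2$, the map $I_n$ is continuous from $L^p(\nu^{\otimes n})$ to $L^p(\P)$. For $p=2$ these maps are isometries with orthogonal ranges.

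Iterating \eqref{mild} and reversing time by $t\mapsto1-t$, we obtain
\begin{equation}\label{chaos}
u^\eps(1,x)=\bar u(0,x)+\sum_{n\ge1}I_n\big(\bar u(t_n,x_n)K_n\big),\qquad K_n=\prod_{i=1}^nz_i\,g_{\tau_i}(x_i-x_{i-1}).
\end{equation}
Here $\bar u(t,\cdot)=P_{1-t}u_0$, the \emph{root} is $(t_0,x_0)=(0,x)$, and $\tau_i=t_i-t_{i-1}$. We write $k_n=K_n/g_{t_1}(x_1-x)$ for the kernel without its root. We use the coordinates
\[
\tau_i=\eps^{s_i},\qquad|z_i|=\eps^{r_i},\qquad x_i-x_{i-1}=\sqrt{\tau_i}\,\xi_i,\qquad |\xi|^2=\sum\nolimits_i|\xi_i|^2 .
\]
Let $\Lambda_\eps=\dd s\,\rho_\eps(\dd r)$ and $\Lambda=\dd s\,\rho(\dd r)$ on $[0,\infty)\times\R$, and $\gamma(\dd\xi)=\pi^{-1}e^{-|\xi|^2}\dd\xi$ on $\R^2$. Since $g_\tau^2=(4\pi\tau)^{-1}g_{\tau/2}$,
\begin{equation}\label{coord}
\text{the image of }K_n^2\,\nu^{\otimes n}\text{ under }(\mathbf s,\mathbf r,\xi)\text{ is the restriction of }\Lambda_\eps^{n}\otimes\gamma^{n}\text{ to }\{t_n\le1\}.
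\end{equation}
This measure has infinite mass, which is why $u^\eps$ has infinite variance.

Proposition~\ref{prop:Lp} shows that in a suitable $L^p$-norm we may insert the weight $e^{-\theta Y}$ into \eqref{coord}, with $\theta$ as large as we like. By Lemma~\ref{lem:tail}, the weighted masses decay geometrically in $n$ for every $b<b_c$. This reduces \eqref{chaos} to finitely many terms and to chains with $Y=0$. On such chains, clusters are asymptotically Gaussian by Lemmas~\ref{lem:clt} and~\ref{lem:infl}.

Parts (ii), (i) and (iii) are deduced from this in Propositions~\ref{prop:EW}, \ref{prop:LN} and~\ref{prop:KPZ}. Part (iv) is the content of Propositions~\ref{prop:point} and~\ref{prop:mass}.
\end{proof}

\section{Details of the proof}\label{sec:proof}

All estimates are for sufficiently small $\eps$, and the threshold for $\eps$ does not depend on $n$ unless $n$ has been fixed. Constants $C$ do not depend on $\eps$, and they depend on $n$ only if $n$ has been fixed.

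\subsection{The critical value}

We need three properties of $Y$. A \emph{block} is a set of consecutive indices. First, \eqref{Y} gives
\begin{equation}\label{add}
Y\big((s_i,r_i)_{i\le n}\big)=Y\big((s_i,r_i)_{i\le k}\big)+Y\big((s_i,r_i)_{k<i\le n}\big)\quad\text{if }s_{k+1}\le\min_{i\le k}s_i .
\end{equation}
Second, let $Y^0(B)$ be the value of $Y$ on $(s_i,r_i)_{i\in B}$ after the first $s_i$ of the block $B$ has been replaced by $0$. Taking the union of maximizing sets, we get
\begin{equation}\label{super}
Y\ge Y^0(B_1)+\dots+Y^0(B_m)\quad\text{for disjoint blocks }B_1,\dots,B_m .
\end{equation}
Third, use the blocks $\{i-1,i\}$ with $i$ even, and then those with $i$ odd together with $\{1\}$, which keeps its value $s_1$. With $r_0=0$ this gives
\begin{equation}\label{ei}
2Y\ge\sum_{i=1}^ne_i,\qquad e_i=(s_i-r_{i-1}^+-r_i^+)^+,\qquad\int_0^\infty e^{-e_i}\,\dd s_i\le(1+r_{i-1}^+)(1+r_i^+).
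\end{equation}

\begin{Lemma}\label{lem:c}
We have $0<b_c<\infty$ and
\begin{equation}\label{clow}
c_n(s)\ge(2r_+)^{-1}b_c^{-n}(1-s/r_-)^{n-1},\qquad0\le s<r_- .
\end{equation}
The constant $V$ is finite for $b<b_c$ and tends to infinity as $b\uparrow b_c$. Moreover,
\begin{equation}\label{eV}
1+\sum_{n\ge1}b^n\Lambda^n(Y=0)=e^V .
\end{equation}
\end{Lemma}

\begin{proof}
Let all $r_i\in[r_-,r_+]$. Then $Y=0$ holds if all $s_i\le r_-$, and by \eqref{ei} it forces all $s_i\le2r_+$. Hence $r_-^{n-1}\le c_n(0)\le(2r_+)^{n-1}$. By \eqref{super}, $c_{n+m}(0)\le2r_+c_n(0)c_m(0)$, so Fekete's lemma gives \eqref{clow} for $s=0$.

For $0<s<r_-$ put $\lambda=1-s/r_-$. Since $s\le(1-\lambda)r_i$, we have $Y_A((s+\lambda s_i)_i,\mathbf r)\le\lambda Y_A(\mathbf s,\mathbf r)$. Thus $c_n(s)\ge\lambda^{n-1}c_n(0)$, which proves \eqref{clow}. Integrating it gives $V\ge\frac{r_-}{2r_+}\sum_nn^{-1}(b/b_c)^n$. On the other hand, $G$ is nonincreasing and vanishes beyond $r_+$, so $V\le r_+G(0)$.

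For \eqref{eV}, cut $(\mathbf s,\mathbf r)$ before each running minimum of $\mathbf s$, as in \cite{CSZ17}. Up to a null set, this produces clusters whose first coordinates satisfy $v_1>\dots>v_k$. By \eqref{add}, $Y=0$ if and only if $Y=0$ on each cluster. So the configurations with $k$ clusters contribute $\int_{v_1>\dots>v_k}\prod_jG(v_j)\,\dd v_j=V^k/k!$.
\end{proof}

\begin{Lemma}\label{lem:tail}
If $b<b_c$, there are $\theta_0\ge2$ and $\kappa<1$ such that for all $1\le i\le n$ and $\delta\in(0,\infty]$,
\[
\int\one_{\{s_i\le\delta\}}e^{-\theta_0Y}\,\dd\Lambda_\eps^n\le C(\delta\wedge1)\kappa^n .
\]
\end{Lemma}

\begin{proof}
Choose $k$ with $(1+r_+)^2b^kc_k(0)<1$, and let
\[
J_\eps(\theta)=\int(1+r_1^+)(1+r_k^+)\,e^{-\theta Y^0(\{1,\dots,k\})-e_2-\dots-e_k}\,\dd s_2\cdots\dd s_k\,\rho_\eps^{\otimes k}(\dd\mathbf r).
\]
The integral over $s_2,\dots,s_k$ is continuous in $\mathbf r$ and at most $\prod_j(1+r_j^+)^2$. By \eqref{A} and dominated convergence, $\lim_{\theta\to\infty}\lim_{\eps\to0}J_\eps(\theta)\le(1+r_+)^2b^kc_k(0)$. Fix $\theta>0$ and $\kappa<1$ with $J_\eps(\theta)\le\kappa^k$ for small $\eps$, and put $\theta_0=\theta+2$.

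Cut each of $\{1,\dots,i-1\}$ and $\{i,\dots,n\}$ into blocks of length $k$ and fewer than $k$ singletons. By \eqref{super} and \eqref{ei},
\[
e^{-\theta_0Y}\le\prod_{B\text{ of length }k}e^{-\theta Y^0(B)}\prod_{j=1}^ne^{-e_j}.
\]
If $j$ is the first index of a piece, then $s_j$ appears only in $e_j$, and we integrate it out by \eqref{ei}. For $j=i$, the indicator gives an extra factor $\delta\wedge1$. What remains factorizes. Each of the at least $n/k-2$ blocks contributes at most $J_\eps(\theta)$, and each singleton at most $\int(1+r^+)^2\rho_\eps(\dd r)\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{explicit}]
Let $m_s^n$ be the image under $Y$ of the measure of integration in \eqref{cn}, and $m_s=\sum_nb^nm^n_s$. Thus $G(s)=m_s(\{0\})$, and each $m_s^n$ is locally finite by \eqref{ei}.

Consider a cluster with $s_1=s$, $n\ge2$ and $w=\min_{i\ge2}s_i=s_{k+1}$. Raising $s_1$ to $w$ increases each $Y_A$ with $A\neq\emptyset$ by $w-s$. By \eqref{add},
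\[
Y=\big(Y'+Y''-(w-s)\big)^+,
\]
where $Y'$ and $Y''$ belong to two clusters of lengths $k$ and $n-k$, both with first coordinate $w$. If $T_h$ denotes the image under $y\mapsto(y-h)^+$, we obtain the Derrida--Retaux equation
\begin{equation}\label{DR}
m_s=T_{1-s}m_1+\int_s^1T_{w-s}(m_w*m_w)\,\dd w,\qquad0\le s\le1 .
\end{equation}
It is an identity of power series in $b$, and it determines the $m_s^n$ recursively from $m_1$.

If $s_1=1$, then all $s_i\ge1=r_i$, so $Y=\sum_i(s_i-1)$. Hence $m_1=b(\delta_0+be^{by}\dd y)$. As in \cite{DR,HMP}, we look for a solution of the form $m_s=F(\delta_0+Be^{By}\dd y)$ on $[0,\infty)$, where $F$ and $B$ are functions of $1-s$. Then
\[
m_s*m_s=F^2\big(\delta_0+(2B+B^2y)e^{By}\dd y\big).
\]
Under $T_h$ the density moves to the left at unit speed, and the mass that reaches $0$ stays there. So \eqref{DR} holds if $F(0)=B(0)=b$ and
\[
F'=F^2+FB,\qquad(FBe^{By})'=FB^2e^{By}+F^2(2B+B^2y)e^{By}.
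\]
Both equations follow from $F'=F(F+B)$ and $B'=FB$. These are solved by $B=be^v$ and $F=b(1+v)e^v$ with $v=\Psi^{-1}(b(1-s))$, because $v'=F$.

This solution is analytic in $b$ near $0$ and vanishes at $b=0$, so its Taylor coefficients are the $m^n_s$. Therefore $\sum_nc_n(s)b^n$ is the Taylor series of $b(\Psi^{-1})'(b(1-s))$. The function $(\Psi^{-1})'$ is real analytic on $[0,\Psi(\infty))$ and unbounded at the right endpoint. A power series with nonnegative coefficients is singular at its radius of convergence (Pringsheim's theorem), so $b_c=\Psi(\infty)$. Finally, $V=\int_0^1G=\Psi^{-1}(b)$ and $D=(\Psi^{-1})'(b)=(1+V)e^V$.
\end{proof}

\subsection{Moment bounds}

The next inequality does not involve the heat kernel. For $A\subseteq\{1,\dots,n\}$ we write $\zeta_A=(\zeta_i)_{i\in A}$, and $\nu^A$ for the corresponding product measure.

\begin{Lemma}\label{lem:interp}
For each $A$, let $q_A(\zeta_A)\in[0,\infty)$ satisfy $\int q_A\,\dd\nu^A\le1$, with $q_\emptyset=1$, and put $q=\max_Aq_A$. Let $\vartheta\in(0,1)$ and $p=2/(1+\vartheta)$. Then for every kernel $h\in L^p(\nu^{\otimes n})$,
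\[
\|I_n(h)\|_p^2\le5^{n\vartheta}\int|h|^2q^{-\vartheta}\,\dd\nu^{\otimes n}.
\]
\end{Lemma}

\begin{proof}
By truncation it suffices to consider elementary kernels, which we allow to be complex. Split $\mu-\nu$ into $\mu$ and $-\nu$ in the coordinates belonging to $A$. Since $h$ vanishes when two points coincide, $I_{n-|A|}(h(\zeta_A,\cdot))$ is unchanged if points of $\zeta_A$ are added to $\mu$. The multivariate Mecke formula \cite[Chapter~4]{LP}, applied to each of the $2^{|A|}$ terms, and the Cauchy--Schwarz inequality give
\[
\E|I_n(h)|\le2^{|A|}\int\Big(\int|h|^2\,\dd\nu^{A^c}\Big)^{1/2}\dd\nu^A\le2^{|A|}\Big(\int|h|^2q_A^{-1}\,\dd\nu^{\otimes n}\Big)^{1/2}.
\]
Partition $E^n$ according to which $A$ attains the maximum $q$, and apply this bound on each part. As $\sum_A4^{|A|}=5^n$, the operator $I_n$ has norm at most $5^{n/2}$ from $L^2(q^{-1}\nu^{\otimes n})$ to $L^1(\P)$. It has norm one from $L^2(\nu^{\otimes n})$ to $L^2(\P)$. By the Riesz--Thorin theorem with change of measure \cite{SW}, it has norm at most $5^{n\vartheta/2}$ from $L^2(q^{-\vartheta}\nu^{\otimes n})$ to $L^p(\P)$.
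\end{proof}

For $A=\{i_1<\dots<i_m\}$, let $T_j=t_{i_j}-t_{i_{j-1}}$ and $X_j=x_{i_j}-x_{i_{j-1}}$. A sum of $k$ gaps lies between the largest of them and $2^k$ times the largest. This and the Cauchy--Schwarz inequality give
\begin{equation}\label{weights}
2^{-n}e^{\ell Y_A}\le\prod_{j=1}^m\frac{|z_{i_j}|}{T_j}\le e^{\ell Y_A},\qquad\frac{|X_j|^2}{T_j}\le\sum_{i_{j-1}<i\le i_j}|\xi_i|^2 .
\end{equation}
Let $\Lambda_0^n$ be the measure $\Lambda^n$ with $\dd s_1$ replaced by $\delta_0(\dd s_1)$, so that $c_n(0)=\Lambda_0^n(Y=0)$.

\begin{Proposition}\label{prop:Lp}
Let $\chi$ be a measurable function on chains with $|\chi|\le1$, possibly depending on $\eps$. For $\theta>0$, $\vartheta=\theta/(2\ell-1)$ and $p=2/(1+\vartheta)$,
\begin{equation}\label{Lp}
\|I_n(\chi K_n)\|_p^2\le C^{n\vartheta}\int\chi^2e^{-\theta Y+\vartheta|\xi|^2}K_n^2\,\dd\nu^{\otimes n}.
\end{equation}
If $b<b_c$ and $\theta=\theta_0$, there is $\kappa_1<1$ such that for all $i\le n$ and $\delta\in(0,\infty]$,
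\begin{equation}\label{geom}
\|I_n(\chi\one_{\{s_i\le\delta\}}K_n)\|_p^2\le C(\delta\wedge1)\kappa_1^n .
\end{equation}
For fixed $n$ and a bounded continuous function $F(\mathbf s,\mathbf r)$,
\begin{align}
\limsup_{\eps\to0}\|I_n(\chi FK_n)\|_1^2&\le b^n\int_{\{Y=0\}}F^2\,\dd\Lambda^n,\label{lim1}\\
\limsup_{\eps\to0}\ \ell\,\|I_n(\chi F\one_{\{t_1\ge1/2\}}K_n)\|_1^2&\le b^n\int_{\{Y=0\}}F^2\,\dd\Lambda_0^n .\label{lim2}
\end{align}
\end{Proposition}

\begin{proof}
Apply Lemma~\ref{lem:interp} with
\[
q_A=\prod_{j=1}^mC_0^{-1}\Big(\frac{|z_{i_j}|}{T_j}\Big)^{2-1/\ell}e^{-|X_j|^2/T_j}\one_{\{0<T_j\le1\}}.
\]
Each factor integrates to $C_0^{-1}\pi\ell\int|z|^{2-1/\ell}Q^\eps(\dd z)$. By \eqref{pmom}, this is at most one for a suitable constant $C_0\ge1$. By \eqref{weights}, $q\ge(4C_0)^{-n}e^{(2\ell-1)Y-|\xi|^2}$ on chains, which proves \eqref{Lp}.

We have $\int e^{\vartheta|\xi|^2}\dd\gamma^n=(1-\vartheta)^{-n}$, and $C^\vartheta/(1-\vartheta)\to1$ as $\eps\to0$. So \eqref{geom} follows from \eqref{coord} and Lemma~\ref{lem:tail}, for any $\kappa_1\in(\kappa,1)$.

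For $\theta\ge2$, \eqref{A} and \eqref{ei} imply $\int F^2e^{-\theta Y}\dd\Lambda^n_\eps\to b^n\int F^2e^{-\theta Y}\dd\Lambda^n$. Since $\|\cdot\|_1\le\|\cdot\|_p$, we obtain \eqref{lim1} by letting $\eps\to0$ in \eqref{Lp} and then $\theta\to\infty$. The same argument gives \eqref{lim2}, because $t_1\ge\frac12$ implies $0\le s_1\le1/\ell$.
\end{proof}

The chains that remain are handled by a central limit theorem. Splitting a chaos into independent pieces for this purpose is an idea from \cite{CC}. The fourth moment bound in the proof is a Poisson version of a Rosenthal inequality in \cite{GLZ}. Put
\[
M(h)=\max_{A\ne\emptyset}\,\sup_{\zeta_A}\int h^2\,\dd\nu^{A^c}.
\]

\begin{Lemma}\label{lem:clt}
Fix $N$ and let $h_1,\dots,h_N$ be kernels, depending on $\eps$, with $\sum_n\|h_n\|_2^2\to v$ and $M(h_n)\to0$. Suppose that there are partitions of $(0,1]$ into intervals $J$ such that $\sup_J\|h_n\one_{\{t_1\in J\}}\|_2\to0$, and such that the restriction of $h_n$ to chains meeting two intervals tends to $0$ in $L^2$. Then $\sum_nI_n(h_n)\tod\mathcal N(0,v)$.
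\end{Lemma}

\begin{proof}
We first show that
\begin{equation}\label{four}
\E[I_n(h)^4]\le C\sum_A\int\Big(\int h^2\,\dd\nu^{A^c}\Big)^2\dd\nu^A\le C\big(\|h\|_2^2+M(h)\big)\|h\|_2^2 .
\end{equation}
By Fatou's lemma we may take $h$ elementary. We prove the first inequality by induction on $n$, for kernels with values in a Hilbert space $\mathcal H$. Let $F=I_n(h)$, and let $\nabla_\zeta F$ be the change in $F$ when a point $\zeta$ is added to $\mu$. The Poincar\'e inequality $\operatorname{Var}X\le\int\E[(\nabla_\zeta X)^2]\,\nu(\dd\zeta)$ \cite[Chapter~18]{LP}, applied to $X=\|F\|^2$, and Young's inequality give
\[
\E\|F\|^4\le2(\E\|F\|^2)^2+64\,\E\|\nabla F\|^4_{L^2(\nu;\mathcal H)}+4\int\E\|\nabla_\zeta F\|^4\,\nu(\dd\zeta).
\]
Now $\nabla_\zeta F$ is the sum over $i$ of the integrals of order $n-1$ obtained by setting $\zeta_i=\zeta$. The induction hypothesis bounds the second term by the summands with $i\notin A$, and the third by those with $i\in A$. This proves \eqref{four}.

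After discarding the chains that meet two intervals, $\sum_nI_n(h_n)$ is a sum of independent centered variables, one for each $J$. By \eqref{four}, the sum of their fourth moments tends to $0$. Lyapunov's theorem applies.
\end{proof}

To integrate out points of a chain, we will use the following bounds. If $k$ consecutive gaps are restricted to $[\eps^R,1]$, then
\begin{equation}\label{gaps}
\int\prod_{i=1}^k\frac{\dd\tau_i}{\tau_i}\le(R\ell)^k,\qquad\int_{\tau_1+\dots+\tau_k=T}\frac{\dd\tau_1\cdots\dd\tau_{k-1}}{\tau_1\cdots\tau_k}\le\frac{k^2(R\ell)^{k-1}}{T}.
\end{equation}
The second bound holds because one of the gaps is at least $T/k$. In our applications, each integrated point also brings a factor of at most $\sigma^2=O(1/\ell)$, so it costs only a constant.

Let $O_n$ be the set of clusters of length $n$ with $Y_A<0$ for all $A\neq\emptyset$. It is open in $[0,\infty)^n\times\R^n$. It differs from the set of clusters with $Y=0$ by a null set of both $\Lambda^n$ and $\Lambda_0^n$. Indeed, on clusters we have $Y_{\{i\}}=s_1-r_i$, while $Y_A$ with $|A|\ge2$ increases strictly under a common shift of $s_2,\dots,s_n$. A \emph{cutoff} is a continuous function with values in $[0,1]$ and compact support in $O_n$. On the support of a cutoff there are $\eta,R>0$ such that
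\begin{equation}\label{margin}
Y_A\le-\eta\ \text{ for }A\ne\emptyset,\qquad\tau_i\ge\eps^R,\qquad t_n-t_1\le n\eps^\eta t_1 .
\end{equation}

\begin{Lemma}\label{lem:infl}
For fixed $n$ and a fixed cutoff $H$, we have $M(HK_n)\le C\eps^{2\eta}$.
\end{Lemma}

\begin{proof}
Fix $\zeta_A$ and write $g_\tau^2=(4\pi\tau)^{-1}g_{\tau/2}$. Integrating the Gaussian densities over the positions outside $A$ leaves $\prod_jg_{T_j/2}(X_j)\le\prod_jT_j^{-1}$. Integrating the times and jump sizes outside $A$ by \eqref{gaps}, we get $\int H^2K_n^2\,\dd\nu^{A^c}\le C\prod_jz_{i_j}^2/T_j^2$. The integral vanishes unless $\zeta_A$ is part of a chain in the support of $H$. In that case the product is at most $\eps^{2\eta}$, by \eqref{weights} and \eqref{margin}.
\end{proof}

\subsection{Characterization of the limit}

In this subsection $b<b_c$.

\begin{Proposition}\label{prop:EW}
Part (ii) of Theorem~\ref{main} holds.
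\end{Proposition}

\begin{proof}
By the Cram\'er--Wold device, it suffices to study $S=\sigma^{-1}\sum_j\langle u^\eps(t^j,\cdot)-P_{t^j}u_0,\phi_j\rangle$ with $t^j\le\frac12$. Reversing time as in \eqref{chaos},
\[
S=\sum_{n\ge1}I_n(h_n),\qquad h_n=\sigma^{-1}a(t_1,x_1)\,k_n\,\bar u(t_n,x_n),\qquad a(t,\cdot)=\sum_j\one_{\{t>1-t^j\}}P_{t-1+t^j}\phi_j .
\]
The claimed limit is centered Gaussian with variance $D\|a\bar u\|^2$, where the norm is that of $L^2((0,1)\times\R^2)$. Since $|\phi_j|\le Cg_{1-t^j}$, we have $|h_n|\le C\sqrt\ell\,\one_{\{t_1\ge1/2\}}|K_n|$, with the root at the origin.

Choose cutoffs $H_1,\dots,H_N$ and put $S'=\sum_{n\le N}I_n(H_nh_n)$. By \eqref{geom} and \eqref{lim2},
\[
\limsup_{\eps\to0}\|S-S'\|_1\le C\sum_{n>N}\kappa_1^{n/2}+C\sum_{n\le N}\Big(b^n\int_{\{Y=0\}}(1-H_n)^2\,\dd\Lambda_0^n\Big)^{1/2}.
\]
The right-hand side tends to $0$ as $H_n\uparrow\one_{O_n}$ and then $N\to\infty$.

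On the support of $H_n$, we have $(t_n,x_n)-(t_1,x_1)\to0$ uniformly for bounded $\xi$. The function $\bar u$ is bounded and continuous for $t<1$. Hence \eqref{coord} and \eqref{pmom} give
\[
\|H_nh_n\|_2^2\longrightarrow\|a\bar u\|^2\,b^{n-1}\int H_n^2\,\dd\Lambda_0^n .
\]
They also show that the chains with $t_1$ in a given set contribute at most $C$ times the Lebesgue measure of that set. By Lemma~\ref{lem:infl}, $M(H_nh_n)\le C\ell\eps^{2\eta}$. In view of \eqref{margin}, Lemma~\ref{lem:clt} applies with intervals of length $\eps^{\eta/2}$. So $S'$ has a centered Gaussian limit. Its variance tends to $\|a\bar u\|^2\sum_nb^{n-1}c_n(0)=D\|a\bar u\|^2$ as the cutoffs are removed.
\end{proof}

For the pointwise limit, we approximate the solution by a product of independent factors, one for each range of scales. For polymers this was done in \cite{CoD}.

\begin{Proposition}\label{prop:LN}
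Part (i) of Theorem~\ref{main} holds.
\end{Proposition}

\begin{proof}
Fix integers $m$ and $N$. For $1\le j\le\lceil mr_+\rceil$ and $n\le N$, choose a cutoff $H_{n,j}$ supported in $\{(j-1)/m<s_1<j/m\}$. Let $W_j(y)=\sum_{n\le N}I_n(H_{n,j}K_n)$, with the root at $y$. By \eqref{margin}, $W_j$ depends only on the noise in the time interval $(\eps^{j/m},\eps^{(j-1)/m})$. So the $W_j$ are independent.

\emph{Step 1: the factors are asymptotically Gaussian.} We have $\int g_t(x-y)g_t(x-y')\,\dd x=(4\pi t)^{-1}e^{-|y-y'|^2/4t}$. Therefore
\begin{equation}\label{cov}
\E[W_j(y_i^\eps)W_j(y_{i'}^\eps)]\longrightarrow\sum_{n\le N}b^n\int H_{n,j}^2\one_{\{s_1<s_{ii'}\}}\,\dd\Lambda^n .
\end{equation}
Call this limit $v_j$ when $i=i'$, and note that $v_j\le G(0)/m$. Apply Lemma~\ref{lem:clt} to linear combinations of the $W_j(y_i^\eps)$, $i\le k$, with the intervals $(e^{-l-1},e^{-l}]$, $l\ge0$. Each interval carries variance $O(1/\ell)$, the chains meeting two intervals carry variance $O(\eps^\eta)$, and $M$ tends to $0$ by Lemma~\ref{lem:infl}. So $(W_j(y^\eps_i))_{i\le k}$ has a centered Gaussian limit with covariance \eqref{cov}.

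\emph{Step 2: the kernel of the product.} Fix one root $y^\eps\to y$. The product $\prod_j(1+W_j(y^\eps))$ equals $1$ plus a finite sum of integrals $I_n(\tilde f)$, where
\[
\tilde f=\bigotimes_{l=1}^d\big(H_{n_l,j_l}K_{n_l}\big),\qquad j_1>\dots>j_d,\qquad n=n_1+\dots+n_d .
\]
In $\tilde f$, each block is attached directly to the root. Compare it with $f=(\bigotimes_lH_{n_l,j_l})K_n$, in which each block is attached to the preceding one. Both $\|f\|_2^2$ and $\|\tilde f\|_2^2$ tend to $b^n\prod_l\int H_{n_l,j_l}^2\dd\Lambda^{n_l}$.

Let $i$ be the first index of a block. Uniformly on the support of $f$ and for bounded $\xi$, we have $t_{i-1}/t_i\to0$ and $|x_{i-1}-y^\eps|^2/t_i\to0$, and hence $(\tilde f-f)/K_n\to0$. As $f\tilde f\ge0$, it follows that $\liminf\langle f,\tilde f\rangle\ge\lim\|f\|_2^2$. Therefore $\|f-\tilde f\|_2\to0$. In the same way, $\bar u(t_n,x_n)\to\bar u(0,y)$ on the support of $f$, so $\|(\bar u(t_n,x_n)-\bar u(0,y))f\|_2\to0$.

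Let $F_n$ be the sum of all the functions $\bigotimes_lH_{n_l,j_l}$ of total length $n$. Their supports are disjoint, since the blocks start exactly at the running minima of $\mathbf s$. By \eqref{add}, $0\le F_n\le\one_{\{Y=0\}}$. We have shown that
\[
\bar u(0,y^\eps)+\sum_nI_n\big(\bar u(t_n,x_n)F_nK_n\big)-\bar u(0,y)\prod_j(1+W_j(y^\eps))\longrightarrow0\quad\text{in }L^2 .
\]

\emph{Step 3: the remainder.} Put $d_n=b^n\int(\one_{\{Y=0\}}-F_n^2)\,\dd\Lambda^n$. By \eqref{eV}, $\sum_nd_n=e^V-\prod_j(1+v_j)$. Since $(1-F_n)^2\le1-F_n^2$, we obtain from \eqref{chaos}, \eqref{geom} and \eqref{lim1} that
\begin{equation}\label{rem}
\limsup_{\eps\to0}\Big\|u^\eps(1,y^\eps)-\bar u(0,y)\prod_j(1+W_j(y^\eps))\Big\|_1\le C\sum_n(\kappa_1^n\wedge d_n)^{1/2}.
\end{equation}
Now let each $H_{n,j}$ increase to the indicator of $O_n\cap\{(j-1)/m<s_1<j/m\}$, then let $N\to\infty$, and finally $m\to\infty$. Then $\sum_jv_j\to V$ and $\max_jv_j\to0$. So $\prod_j(1+v_j)\to e^V$, and the right-hand side of \eqref{rem} tends to $0$. The covariances \eqref{cov}, summed over $j$, tend to $\int_0^{s_{ii'}}G$. Expanding $\log(1+w)$ to second order shows that the limiting products converge in law to $(e^{N_i-V/2})_{i\le k}$.
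\end{proof}

From here on the jumps are positive. For $t\le1$ and a probability measure $\alpha$ on $\R^2$, put
\[
Z_t(x)=1+\sum_nI_n(\one_{\{t_n\le t\}}K_n),\qquad Z^\alpha_t=\int Z_t(x)\,\alpha(\dd x).
\]
These are martingales in $t$, and $Z_1=u^\eps(1,\cdot)$ if $u_0=1$. We will use two facts.

\emph{Thinning.} If $Q'\le Q^\eps$, then $\mu$ is the sum of a Poisson measure $\mu'$ with L\'evy measure $Q'$ and an independent one. Conditioning term by term shows that $\E[Z_t(x)\mid\mu']$ is the corresponding quantity for $Q'$.

\emph{Positivity} (see \cite{BL22} and \cite[Section~1.3]{BCL}). For a finite L\'evy measure $Q'\le Q^\eps$, integrating out the compensator gives
\begin{equation}\label{pos}
Z_t(x)=e^{-t\int z\,Q'(\dd z)}\Big(1+\sum_n\int\one_{\{t_n\le t\}}K_n\,\dd(\mu')^{\otimes n}\Big).
\end{equation}
The general case is the $L^1$-limit of these as $Q'\uparrow Q^\eps$. Likewise, \eqref{SHE} has a nonnegative fundamental solution with mean $g$, which satisfies the Chapman--Kolmogorov equation. In particular, $|u^\eps(1,x)|\le\|u_0\|_\infty Z_1(x)$.

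The next proof uses successive passage times, in the spirit of \cite{MN}.

\begin{Lemma}\label{lem:neg}
For every $q>0$, we have $\limsup_{\eps\to0}\sup_{t\le1}\E[Z_t(0)^{-q}]<\infty$.
\end{Lemma}

\begin{proof}
By Proposition~\ref{prop:LN}, there is $c\in(0,1)$ with $2\P(Z_1(0)\le2c)\le c^{q+1}$ for small $\eps$. Let $\hat Z$ belong to a finite measure $Q'\le Q^\eps$. Doob's inequality, thinning and Jensen's inequality give, for every $\alpha$,
\[
\P\Big(\inf_{t\le1}\hat Z_t^\alpha\le c\Big)\le c^{-1}\E[(2c-\hat Z_1^\alpha)^+]\le c^{-1}\E[(2c-Z_1(0))^+]\le c^{q+1}.
\]
By \eqref{pos}, $\hat Z_t(0)$ has no negative jumps, so it equals $c^k$ when it first enters $[0,c^k]$. Conditionally on the past, it then continues as $c^k$ times a copy of $\hat Z^\alpha$, where $\alpha$ is the normalized fundamental solution at that time. Hence $\P(\inf_{t\le1}\hat Z_t(0)\le c^k)\le c^{k(q+1)}$ for all $k$. This bounds $\E[\hat Z_t(0)^{-q}]$ uniformly in $Q'$, and Fatou's lemma finishes the proof.
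\end{proof}

We now linearize the logarithm around a local approximation, following the strategy of \cite{CSZ20}.

\begin{Proposition}\label{prop:KPZ}
Part (iii) of Theorem~\ref{main} holds.
\end{Proposition}

\begin{proof}
Take $p$ and $\vartheta$ as in \eqref{geom}, so that $p\to2$. Let $t_*=\ell^{-16}$ and $Z_*=Z_{t_*}$. A chain with $t_n>t_*$ has $s_i\le\log(n/t_*)/\ell$ for some $i$. So \eqref{geom} gives
\begin{equation}\label{incr}
\sup_{t\le1}\|Z_t(x)\|_p\le C,\qquad\|Z_1(x)-Z_*(x)\|_p^2\le C\ell^{-1}\log\ell .
\end{equation}
Below, $o(\sigma)$ refers to the $L^1$-norm.

\emph{Step 1: $\langle\log Z_*-\E[\log Z_*],\phi\rangle=o(\sigma)$.} Let $Z_\circ(x)$ be the conditional expectation of $Z_*(x)$ given the noise within spatial distance $\ell^{-4}$ of $x$. The difference $Z_*(x)-Z_\circ(x)$ consists of chains that leave this ball by time $t_*$. By \eqref{weights} they satisfy $|\xi|^2\ge\ell^8$, so their indicator is at most $e^{\vartheta(|\xi|^2-\ell^8)}$. Thus \eqref{Lp} and Lemma~\ref{lem:tail} give $\|Z_*(x)-Z_\circ(x)\|_p\le Ce^{-\ell}$.

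By Jensen's inequality, Lemma~\ref{lem:neg} also holds for $Z_\circ$. Hence $\|\log Z_*(x)-\log Z_\circ(x)\|_1\le Ce^{-\ell}$, and $\log Z_\circ(x)$ has bounded variance. Values of $Z_\circ$ at distance greater than $2\ell^{-4}$ are independent, so $\operatorname{Var}\langle\log Z_\circ,\phi\rangle\le C\ell^{-8}$.

\emph{Step 2: linearization.} Let $\mathcal R=Z_1/Z_*-1$, which is centered. For $w>0$ we have $|\log w-w+1|\le C|w-1|^{3/2}(1+w^{-1})$. By H\"older's inequality, Lemma~\ref{lem:neg} and \eqref{incr},
\[
\E|\log Z_1-\log Z_*-\mathcal R|\le C\,\E\big[|Z_1-Z_*|^{3/2}\big(Z_*^{-3/2}+Z_*^{-1/2}Z_1^{-1}\big)\big]\le C(\ell^{-1}\log\ell)^{3/4}=o(\sigma).
\]
It remains to show that $\langle\mathcal R,\phi\rangle=\langle Z_1-1,\phi\rangle+o(\sigma)$.

\emph{Step 3: averaging.} Let $\mathcal Z(x,y)$ be the fundamental solution over the reversed time interval $[0,t_*]$, and let $u_*=u^\eps(1-t_*,\cdot)$, which is independent of $\mathcal Z$. Then $Z_*(x)=\int\mathcal Z(x,y)\,\dd y$ and $Z_1(x)=\int\mathcal Z(x,y)u_*(y)\,\dd y$. Also, $\int\mathcal Z(x,y)\,\dd x$ has the law of $Z_*(0)$. Define
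\[
\alpha_x(y)=(Z_*(x)^{-1}\wedge\ell)\,\mathcal Z(x,y)\one_{\{|x-y|\le\ell^{-4}\}},\qquad\Phi(y)=\int\phi(x)\alpha_x(y)\,\dd x-\phi(y).
\]
The mass defect $d(x)=1-\int\alpha_x(y)\,\dd y$ lies in $[0,1]$. By Lemma~\ref{lem:neg},
\[
\E[d(x)]\le\P(Z_*(x)<1/\ell)+\ell\int_{|y|>\ell^{-4}}g_{t_*}(y)\,\dd y\le C\ell^{-8}.
\]
Since $\E|u_*(y)-1|\le2$, we get $\langle\mathcal R,\phi\rangle=\langle u_*-1,\phi\rangle+\langle u_*-1,\Phi\rangle+o(\sigma)$.

For deterministic $a$, the Burkholder--Davis--Gundy inequality, \eqref{pmom} and \eqref{incr} give, in the original direction of time,
\begin{equation}\label{BDG}
\E\Big|\int_0^1\int_{\R^2}a\,u^\eps\,\dd L^\eps\Big|^p\le C\sigma^2\int_0^1\|a(t,\cdot)\|_{L^p}^p\,\dd t .
\end{equation}
By \eqref{mild}, the choice $a=P_{1-t}\phi-\one_{\{t<1-t_*\}}P_{1-t_*-t}\phi$ shows that $\langle Z_1-u_*,\phi\rangle=o(\sigma)$. Applied conditionally on $\mathcal Z$, \eqref{BDG} also gives
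\[
\E|\langle u_*-1,\Phi\rangle|^p\le C\sigma^2\int_0^1\E\|P_t\Phi\|_{L^p}^p\,\dd t .
\]
The function $\Phi$ is supported in a fixed compact set, and $\E|\Phi(y)|^p\le C\ell^2$. So the times $t\le\ell^{-3}$ contribute $O(1/\ell)$ to the last integral. For $t\le1$, both $g_t$ and its gradient have $L^p$-norm at most $C/t$, so
\[
\|P_t\Phi\|_{L^p}\le Ct^{-1}\int|\phi(x)|\,(\ell^{-4}+d(x))\,\dd x .
\]
As $\|d(x)\|_p\le C\ell^{-4}$, the times $t>\ell^{-3}$ also contribute $O(1/\ell)$. Since $\sigma^2\le\sigma^p$, we conclude that $\langle u_*-1,\Phi\rangle=o(\sigma)$.
\end{proof}

\subsection{Necessity of the condition $b<b_c$}

The jumps are still positive. Since $|u^\eps(1,x)|\le\|u_0\|_\infty Z_1(x)$, part (iv) of Theorem~\ref{main} follows from the next two propositions. The first uses a monotonicity argument, as in \cite{CSZ17}.

\begin{Proposition}\label{prop:point}
If $b\ge b_c$, then $\E[Z_1(0)^{1/2}]\to0$.
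\end{Proposition}

\begin{proof}
Let $b'<b_c$ and thin the noise to $(b'/b)Q^\eps$, which satisfies \eqref{A} with $b'$ in place of $b$. Let $V'$ be the corresponding value of $V$. Jensen's inequality, Proposition~\ref{prop:LN} and uniform integrability give $\limsup_{\eps\to0}\E[Z_1(0)^{1/2}]\le e^{-V'/8}$. By Lemma~\ref{lem:c}, $V'\to\infty$ as $b'\uparrow b_c$.
\end{proof}

For spatial averages, we distinguish the law of the noise from its size-biased version by a multilinear statistic. This method comes from \cite{La,BL17,BCT}. The new point is the choice of the statistic: restricting it to chains without rare subconfigurations gives the exact threshold, and also controls its fluctuations under the size-biased law.

\begin{Proposition}\label{prop:mass}
If $b>b_c$, then $\E[Z_1^\alpha\wedge1]\to0$ for every compactly supported probability measure $\alpha$.
\end{Proposition}

\begin{proof}
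By thinning and Jensen's inequality, we may restrict $Q^\eps$ to the jumps with $r\in[r_-/2,r_++1]$. Then $Q^\eps$ is finite and \eqref{A} still holds. Let $B$ be a Brownian motion with initial law $\alpha$. Given $B$, let $\mu_B$ be a Poisson measure with intensity $\nu_B=\one_{(0,1]}(t)\,\dd t\,\delta_{B_t}(\dd x)\,z\,Q^\eps(\dd z)$. Take $(B,\mu_B)$ independent of $\mu$. Formula \eqref{pos} and the Mecke formula give the representation $\E[Z_1^\alpha F(\mu)]=\E[F(\mu+\mu_B)]$ for $F\ge0$, which is due to \cite{BL22}. Hence, for every statistic $X$ and every $\Gamma>0$,
\begin{equation}\label{test}
\E[Z^\alpha_1\wedge1]\le\P\big(X(\mu)>\Gamma/4\big)+\P\big(X(\mu+\mu_B)\le\Gamma/4\big).
\end{equation}

\emph{Step 1: the statistic.} Choose $\lambda\in(\frac12,1)$ and $\eta>0$ such that
\[
\omega=\lambda^2\Big(1-\frac{\eta}{\lambda r_-}\Big)\frac b{b_c}>1 .
\]
Let $n=\lceil\sqrt\ell\rceil$, so that $C^n\eps^c\to0$ for all $C,c>0$. Let $\mathcal G$ be the set of chains of length $n$ such that $t_1\le\frac12$, $|x_1|\le\ell$,
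\[
s_i>\eta\ \text{ and }\ |x_i-x_{i-1}|\le\eps^{\eta/4}\ \text{ for }i\ge2,\qquad Y((\eta,s_2,\dots,s_n),\mathbf r)=0 .
\]
By \eqref{ei}, the gaps $\tau_2,\dots,\tau_n$ of such a chain lie in $[\eps^R,\eps^\eta]$ with $R=2r_++2$. So $h=k_n\one_{\mathcal G}$ is elementary. Set $X(\mu)=\int h\,\dd(\mu-\nu)^{\otimes n}$, and define $\Gamma$ by $\|h\|_2^2=\frac12\pi\ell^2\Gamma$. Thus $\Gamma$ is the integral of $h^2$ over all variables except $(t_1,x_1)$.

We claim that $\Gamma/\ell^2\to\infty$. The portmanteau theorem, applied on a fine finite grid of $[r_-,r_+]$, shows that $\rho_\eps([\lambda r,\infty))\ge\lambda b\,\rho([r,\infty))$ for all $r$ once $\eps$ is small. So $\int F\,\dd\rho_\eps\ge\lambda b\int F(\lambda r)\,\rho(\dd r)$ for every nondecreasing $F\ge0$. The indicator of $\{Y=0\}$ is nondecreasing in each $r_i$, and $Y$ is positively homogeneous. The constraints on $x_i-x_{i-1}$ hold with $\gamma^{n-1}$-probability at least $\frac12$. By \eqref{clow},
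\[
\Gamma\ge\frac{2\pi}{\ell}(\lambda b)^n\lambda^{n-1}c_n(\eta/\lambda)\ge\frac{\pi\omega^n}{r_+\ell}.
\]
This proves the claim. Consequently $X(\mu)/\Gamma\to0$ in $L^2$. By \eqref{test}, it suffices to show that
\begin{equation}\label{shift}
X(\mu+\mu_B)-X(\mu)-\Gamma/2\longrightarrow0\quad\text{in probability.}
\end{equation}
We may work on the event that $\sup_{t\le1}|B_t|\le\ell$ and that $|B_t-B_{t'}|\le\eps^{\eta/4}$ for all $t,t'\le1$ with $|t-t'|\le n\eps^\eta$. Its probability tends to one.

Write $\mu+\mu_B-\nu=(\mu_B-\nu_B)+\nu_B+(\mu-\nu)$. Then $X(\mu+\mu_B)$ splits into $3^n$ terms. They are indexed by the sets $A_1,A_2,A_3$ of coordinates that are integrated against the first, second and third measure. The term with $|A_3|=n$ is $X(\mu)$.

\emph{Step 2: the term with $|A_2|=n$.} On our event it equals $\int_0^{1/2}S_t\,\dd t$, where $S_t$ is the integral with $t_1=t$ fixed and the constraint on $x_1$ dropped. The variable $S_t$ depends only on the increments of $B$ in $[t,t+n\eps^\eta]$, and $0\le S_t\le C^n$ by \eqref{gaps}. Taking expectations produces a second heat kernel for each gap, and $\nu_B$ supplies a second factor $z_i$ for each point. Hence $\E[S_t]=\Gamma$. So $\int_0^{1/2}S_t\,\dd t$ has mean $\Gamma/2$ and variance at most $C^n\eps^\eta$.

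\emph{Step 3: the other terms.} Given $B$, such a term has second moment $\int f^2\,\dd\nu_B^{A_1}\dd\nu^{A_3}$, where $f=\int h\,\dd\nu_B^{A_2}$. Consider two consecutive points of $A_1\cup A_3$, separated by $T$ in time and $y$ in space. By \eqref{weights}, the product of the heat kernels between them is at most $e^{-|y|^2/2T}\prod_i\tau_i^{-1}$. So \eqref{gaps} gives
\[
0\le f\le C^nk_{|A_1\cup A_3|}(\zeta_{A_1\cup A_3}).
\]
Moreover, $f$ vanishes unless $\zeta_{A_1\cup A_3}$ can be completed to a chain in $\mathcal G$ by points on the graph of $B$.

If $A_1=\emptyset$, then $A_2$ and $A_3$ are nonempty, and the first point $(t,x)$ of $A_3$ satisfies $|x-B_t|\le(n+1)\eps^{\eta/4}$. Integrating out the other points by \eqref{gaps}, we bound the second moment by $C^n\eps^{\eta/2}$.

If $A_1=\{i_1<\dots<i_m\}\neq\emptyset$, put $w=z_{i_1}\prod_{j\ge2}z_{i_j}/T_j$. As in Lemma~\ref{lem:infl}, $\int f^2\,\dd\nu^{A_3}\le C^nw^2$. On $\mathcal G$ we have $Y_{A_1}((\eta,s_2,\dots,s_n),\mathbf r)\le0$, which implies $w\le\eps^\eta$. So the second moment is at most
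\[
C^n\eps^\eta\int w\prod_{j\ge2}\one_{\{T_j\ge\eps^R\}}\,\dd\nu_B^{A_1}\le C^n\eps^\eta\sigma^{2m}(R\ell)^{m-1}\le C^n\eps^\eta .
\]
The sum of all terms in this step therefore has conditional $L^2$-norm at most $3^nC^n\eps^{\eta/4}$, which tends to $0$. This proves \eqref{shift}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AR} S.~Asmussen and J.~Rosi\'nski. Approximations of small jumps of L\'evy processes with a view towards simulation. \emph{J. Appl. Probab.} 38, 2001.
\bibitem{BCT} Q.~Berger, F.~Caravenna and N.~Turchi. Strong disorder for stochastic heat flow and 2D directed polymers. arXiv:2508.02478.
\bibitem{BCL} Q.~Berger, C.~Chong and H.~Lacoin. The stochastic heat equation with multiplicative L\'evy noise: existence, moments, and intermittency. \emph{Comm. Math. Phys.} 402, 2023.
\bibitem{BL17} Q.~Berger and H.~Lacoin. The high-temperature behavior for the directed polymer in dimension $1+2$. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53, 2017.
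\bibitem{BL22} Q.~Berger and H.~Lacoin. The continuum directed polymer in L\'evy noise. \emph{J. \'Ec. polytech. Math.} 9, 2022.
\bibitem{CC} F.~Caravenna and F.~Cottini. Gaussian limits for subcritical chaos. \emph{Electron. J. Probab.} 27, 2022.
\bibitem{CSZ17} F.~Caravenna, R.~Sun and N.~Zygouras. Universality in marginally relevant disordered systems. \emph{Ann. Appl. Probab.} 27, 2017.
\bibitem{CSZ20} F.~Caravenna, R.~Sun and N.~Zygouras. The two-dimensional KPZ equation in the entire subcritical regime. \emph{Ann. Probab.} 48, 2020.
\bibitem{CSZ23} F.~Caravenna, R.~Sun and N.~Zygouras. The critical 2d stochastic heat flow. \emph{Invent. Math.} 233, 2023.
\bibitem{CD} C.~Chong and T.~Delerue. Normal approximation of the solution to the stochastic heat equation with L\'evy noise. arXiv:1812.00644.
\bibitem{CK} C.~Chong and P.~Kevei. Intermittency for the stochastic heat equation with L\'evy noise. \emph{Ann. Probab.} 47, 2019.
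\bibitem{CR} S.~Cohen and J.~Rosi\'nski. Gaussian approximation of multivariate L\'evy processes with applications to simulation of tempered stable processes. \emph{Bernoulli} 13, 2007.
\bibitem{CoD} C.~Cosco and A.~Donadini. On the central limit theorem for the log-partition function of 2D directed polymers. arXiv preprint, 2024.
\bibitem{De} T.~Delerue. Normal approximation of the solution to the stochastic wave equation with L\'evy noise. arXiv:1911.01811.
\bibitem{DR} B.~Derrida and M.~Retaux. The depinning transition in presence of disorder: a toy model. \emph{J. Stat. Phys.} 156, 2014.
\bibitem{DHP} H.~Drillick, J.~Hou and S.~Parekh. A universality result for the critical 2d stochastic heat flow. arXiv:2609.15832.
\bibitem{GLZ} E.~Gin\'e, R.~Lata{\l}a and J.~Zinn. Exponential and moment inequalities for $U$-statistics. In \emph{High Dimensional Probability II}. Birkh\"auser, 2000.
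\bibitem{Gu} Y.~Gu. Gaussian fluctuations from the 2D KPZ equation. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 8, 2020.
\bibitem{HMP} Y.~Hu, B.~Mallein and M.~Pain. An exactly solvable continuous-time Derrida--Retaux model. \emph{Comm. Math. Phys.} 375, 2020.
\bibitem{La} H.~Lacoin. New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$. \emph{Comm. Math. Phys.} 294, 2010.
\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.
\bibitem{MN} C.~Mueller and D.~Nualart. Regularity of the density for the stochastic heat equation. \emph{Electron. J. Probab.} 13, 2008.
\bibitem{SLB} E.~Saint Loubert Bi\'e. \'Etude d'une EDPS conduite par un bruit poissonnien. \emph{Probab. Theory Related Fields} 111, 1998.
\bibitem{SW} E.~M.~Stein and G.~Weiss. Interpolation of operators with change of measures. \emph{Trans. Amer. Math. Soc.} 87, 1958.
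\bibitem{Ts} L.-C.~Tsai. Stochastic heat flow by moments. arXiv:2410.14657.
\end{thebibliography}

\end{document}
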